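\documentclass{amsart}
\allowdisplaybreaks[4]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\Ent}{{\rm Ent}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{lem}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{theorem}{section}
\numberwithin{lem}{section}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\title[Weakly random environments without symmetry]{Convergence to Brownian motion of random walks in weakly random environments without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

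\begin{document}

\begin{abstract}
Consider a nearest neighbor random walk on $\Z^d$, $d\ge3$, whose transition probabilities are a small random perturbation of constant ones. Bricmont and Kupiainen proved that the walk is diffusive if the perturbation is i.i.d.\ and isotropic. Here the isotropy assumption is removed. For every sufficiently small i.i.d.\ perturbation the walk has a deterministic velocity and satisfies a quenched invariance principle. The same holds for environments with long range correlations which are obtained by convolution from a field satisfying a logarithmic Sobolev inequality. These include functions of Gaussian fields with covariance decaying like $|x|^{-\nu}$ for any $\nu>2$. We also obtain an algebraic rate of convergence, an invariant density and a local limit theorem.
\end{abstract}

\maketitle

\section{Introduction.}
This paper is about the large time behavior of solutions to the equation
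\be \label{A1}
v(x,t+1) \ = \ T_\om v(\cdot,t)(x) \ = \ \sum_{e\in\mathcal{E}}\om_x(e)v(x+e,t), \quad x\in\Z^d, \ t=0,1,\dots,
\ee
where $\mathcal{E}=\{0,\pm e_1,\dots,\pm e_d\}$ and each $\om_x$ is a probability vector on $\mathcal{E}$. The environment $\om$ is random. We write $P$ for its law and $\langle\cdot\rangle$ for the corresponding expectation. Equation (\ref{A1}) is the backward equation of a Markov chain $X_t$, the random walk in the environment $\om$. Its law when $X_0=x$ is denoted by $P_{x,\om}$, with expectation $E_{x,\om}$, and its $t$ step transition probabilities by $T^t(x,y)$. We are concerned with weak disorder, so
\be \label{B1}
\om_x(e) \ = \ \pi(e)+\ve a_x(e), \qquad |a_x(e)|\le 1, \quad \sum_{e\in\mathcal{E}}a_x(e)=0 .
\ee
Here $\pi$ is a fixed probability vector with $\pi(\pm e_j)>0$ for all $j$, and $\ve$ is small. If $\pi(0)=0$ we require $a_x(0)=0$. The equation is not in divergence form, and in general the walk has no known invariant measure.

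The basic result on this problem is due to Bricmont and Kupiainen \cite{bk}:
\begin{theorem}
Let $d\ge3$ and $\pi(\pm e_j)=1/2d$. Suppose the $a_x, \ x\in\Z^d,$ are i.i.d.\ with a law which is invariant under the isometries of $\Z^d$ fixing the origin. If $\ve$ is sufficiently small, then for almost every $\om$ the diffusively rescaled walk converges in law to a Brownian motion.
\end{theorem}
Their proof is a renormalization group analysis. Sznitman and Zeitouni \cite{sz} proved the corresponding theorem for isotropic diffusions with a finite range of dependence, and Fehrman \cite{f} constructed an invariant measure in that setting. Exit distributions in the isotropic lattice model were studied by Bolthausen and Zeitouni \cite{bz}. Baur and Bolthausen \cite{bb} obtained the exit distributions assuming only invariance under coordinate reflections. Baur \cite{b} proved an invariance principle for such environments when they are also balanced in one direction. In all these works a symmetry forces the effective drift to vanish on every scale.

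There is a second group of results for i.i.d.\ environments with a sufficiently large mean drift. Sznitman \cite{s} showed that a perturbation of the simple random walk is ballistic if the mean drift exceeds $\ve^{\sigma}$, where $\sigma<5/2$ for $d=3$ and $\sigma<3$ for $d\ge4$. See \cite{rs} for a refinement. Regeneration times are then available. They lead to quenched invariance principles \cite{bez,ras} and, for $d\ge4$, to an invariant density and a local limit theorem \cite{bcr}. Neither method applies to a general small perturbation. One difficulty is that the velocity cannot be read off from the mean drift, and may even point the opposite way \cite{bsz}. We do not know of an earlier proof of the central limit theorem for all small i.i.d.\ perturbations. The lecture notes \cite{z} contain further background.

The methods just mentioned also rely on independence at large distances. Bouchaud, Comtet, Georges and Le Doussal \cite{bcgl} considered a weak random drift whose correlations decay like $|x|^{-\nu}$. They predicted that for $d\ge3$ the walk is diffusive if $\nu>2$ and is in general anomalous if $\nu<2$. We know of no proof of the diffusive half of this prediction for drifts which have no special structure, such as being a gradient or divergence free.

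For divergence form equations one can use functional inequalities in place of independence \cite{ns,go}. Conlon and Fahim \cite{cf} observed that this approach extends to long range environments which are a convolution $h*\xi$, where $\xi$ satisfies a Poincar\'{e} inequality. One differentiates with respect to $\xi$ and applies Young's inequality. The $\ell^2$ estimate on the Green's function which is needed for independent variables is then replaced by an $\ell^p$ estimate with $p<2$. We shall apply their idea to (\ref{A1}). We assume that the field $a$ in (\ref{B1}) is of one of two types.

\medskip\noindent
(I) $a_x=\tilde{a}\big((\xi(x+y))_{|y|\le R}\big)$, where $R\ge0$, the variables $\xi(x), \ x\in\Z^d,$ are i.i.d.\ with values in a Euclidean space, and $\tilde{a}$ is measurable.

\medskip\noindent
(II) $a_x=\tilde{a}(h*\xi(x))$, where $\tilde{a}$ is $C^1$ with $\|D\tilde{a}\|_\infty\le1$, and $h$ is a matrix valued function on $\Z^d$ with
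\be \label{C1}
\|h\|_q<\infty \quad {\rm for \ some \ } q {\rm \ with \ } 1\le q<\frac{2d}{d+2} \ .
\ee
The vector valued field $\xi$ is translation invariant with mean zero, and satisfies the logarithmic Sobolev inequality
\be \label{D1}
\Ent[f^2] \ = \ \langle f^2\log f^2\rangle-\langle f^2\rangle\log\langle f^2\rangle \ \le \ C_{LS}\sum_{z\in\Z^d}\big\langle |\pa f/\pa\xi(z)|^2\big\rangle
\ee
for all bounded $C^1$ functions $f$ of finitely many variables.

\medskip
Every i.i.d.\ environment is of type (I). In case (II) the inequality (\ref{D1}) implies a Poincar\'{e} inequality, so the sum defining $h*\xi$ converges in mean square. For an example let the $\xi(x)$ be independent Gaussians and $h(x)=(1+|x|)^{-(d+\nu)/2}$ with $0<\nu<d$. The covariance of $h*\xi$ then decays like $|x|^{-\nu}$, and (\ref{C1}) holds exactly when $\nu>2$. Thus (\ref{C1}) is the condition predicted in \cite{bcgl}. For another example let $\xi=\na\phi$ be the gradient of a massless field with uniformly convex potential, which satisfies (\ref{D1}) by the Bakry--\'{E}mery criterion \cite{l}. Functions of $\na\phi(x)$ are then of type (II) for all $d\ge3$. Following \cite{cf} we can write $\phi=h*\na\phi$ with $h\in\ell^q$ for every $q>d/(d-1)$, so functions of $\phi(x)$ are of type (II) for $d\ge5$.

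The main obstacle in \cite{bk,sz} is the presence of rare regions which can trap the walk. In $\S2$ we control these by a concentration inequality. We consider the least relative entropy required to give the walk a Green's function with bounded $\ell^s$ norm, and show that this random variable has an exponential tail of rate $c/\ve^2$. A bound on the Green's function which holds with probability $1/2$ is thereby converted into a slightly weaker bound which holds with overwhelming probability. The use of a logarithmic Sobolev inequality to improve the integrability of Green's function bounds goes back to Marahrens and Otto \cite{mo} in the divergence form case. In $\S3$ we use this estimate to compare the given environment with a typical one, and close a continuity argument in $\ve$. The argument is the same whether or not the velocity vanishes. It proves the following theorem, in which the {\it data} are $d,\pi,R$ in case (I), and $d,\pi,q,\|h\|_q,C_{LS}$ and the size of the matrix $h$ in case (II).

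\begin{theorem}
Let $d\ge3$ and let the environment (\ref{B1}) be of type (I) or (II). There exists $\ve_0>0$, depending only on the data, such that for $0\le\ve\le\ve_0$ there is a vector $b\in\R^d$ and a positive definite matrix $\Sigma$ with the following properties. For almost every $\om$ the walk is transient, $X_t/t\ra b$ with $P_{0,\om}$ probability $1$, and under $P_{0,\om}$ the process
\be \label{E1}
\ell^{-1/2}\big(X_{[\ell t]}-b\ell t\big), \quad t\ge0,
\ee
converges in law as $\ell\ra\infty$ to Brownian motion with covariance $\Sigma$. Moreover, for every unit vector $u$ the probability $P_{0,\om}(X_t\cdot u\ra+\infty)$ equals $1$ if $b\cdot u>0$ and $0$ otherwise.
\end{theorem}
In particular, at weak disorder the zero-one law for directional transience holds, and a directionally transient walk is ballistic. We do not treat $d=2$ or large $\ve$, and we do not prove that the conclusion fails when (\ref{C1}) is violated.

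In $\S4$ we complete the proof of a quantitative version. Let $\mathcal{N}_\ell$ be the Gaussian measure with mean $\ell b$ and covariance $\ell\Sigma$, and let $g_\ell$ be its density. Let $W(\mu,\mu')$ be the supremum of $|\int v\,d\mu-\int v\,d\mu'|$ over functions $v$ with Lipschitz constant at most $1$. We assume $\pi(0)>0$ to avoid periodicity.
\begin{theorem}
In addition to the assumptions of Theorem 1.2 let $\pi(0)>0$. There exists $\del>0$, depending only on the data, such that for every $k\ge1$ the following holds when $\ve\le\ve_0(k)$. There is a translation invariant field $\rho(x)=\rho(x,\om)>0$ with $\langle\rho(0)\rangle=1$, $\langle\rho(0)^k\rangle\le C$ and $\sum_x\rho(x)T(x,y)=\rho(y)$. For all $\ell\ge1$,
\be \label{F1}
P\Big(W\big(T^\ell(0,\cdot),\mathcal{N}_\ell\big)>C\ell^{1/2-\del}\Big) \ \le \ C\ell^{-k},
\ee
\be \label{G1}
\sum_{y\in\Z^d}\big\langle \ |T^\ell(0,y)-g_\ell(y)\rho(y)| \ \big\rangle \ \le \ C\ell^{-\del} .
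\ee
The constants $\ve_0(k)>0$ and $C$ depend only on $k$ and the data.
\end{theorem}

\section{Entropy Estimate on the Green's Function}
Until the end of $\S3$ we assume $\pi(0)>0$. We put $\kappa=\min_e\pi(e)/2$ and take $\ve\le\kappa/2$. Let $\Om_\kappa$ be the set of all environments with $\om_x(e)\ge\kappa$ for all $x,e$. From now on $|\cdot|$ is the maximum norm on $\R^d$ and on $\R^{\mathcal{E}}$, and $\|\cdot\|_p$ is the norm of $\ell^p(\Z^d)$. In case (II) we set $R=0$.

We fix $r$ with $d-1<r<d$. In case (II) we also require $1/r\le 1/q-1/2$, which is possible by (\ref{C1}). Define
\be \label{A2}
p=\frac{r}{r-1}, \qquad m=\frac{r+d}{4}, \qquad s=\frac{m}{m-1}, \qquad \al=\frac{m}{r}-\frac12 \ .
\ee
Then $p<2$, $1<r/2<m<d/2<r$ and $0<\al<1/8$. H\"older's inequality gives for $g\ge0$ and any $f$ that
\be \label{B2}
\|gf\|_p^2 \ \le \ \|g\|_{r/(r-2)}\sum_y g(y)f(y)^2 \ \le \ \|g\|_s\sum_y g(y)f(y)^2,
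\ee
\be \label{C2}
\|g\|_p \ \le \ \|g\|_1^{1/2-\al}\|g\|_s^{1/2+\al} \ .
\ee
The next lemma contains the concentration properties of the environment which we need.

\begin{lem}
There are constants $C,c>0$ depending only on the data such that:

(i) Let $F,\Gamma:\Om_\kappa\ra\R$ depend on finitely many sites, with $F$ Lipschitz and $\Gamma$ continuous. Suppose that for each $\om\in\Om_\kappa$ there is $w:\Z^d\ra[0,\infty)$ with $\|w\|_p\le\Gamma(\om)$ such that
\be \label{D2}
F(\om)-F(\om') \ \le \ \sum_y w(y)|\om_y-\om'_y|
\ee
whenever $\om'\in\Om_\kappa$ agrees with $\om$ outside a set of the form $\{y:|y-z|\le R\}$. Then
\be \label{E2}
\Ent[e^{\la F}] \ \le \ C\ve^2\la^2\langle \ \Gamma^2e^{\la F} \ \rangle \quad {\rm for \ } \la\ge0.
\ee

(ii) Let $\mathcal{A}\subset\Om_\kappa$ be a closed set depending on finitely many sites, with $P(\mathcal{A})\ge1/4$, and let $M\ge1$. Outside an event of probability at most $Ce^{-cM^2}$, the environment $\om$ has the following property. For every $w\ge0$ of finite support there exists $\om'\in\mathcal{A}$ with
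\be \label{F2}
\sum_y w(y)|\om_y-\om'_y| \ \le \ M\|w\|_p \ .
\ee
\end{lem}
\begin{proof}
Consider first case (I). Let $F^z$ be obtained from $F$ by replacing $\xi(z)$ with an independent copy. The modified logarithmic Sobolev inequality for product measures \cite[Chapter 6]{blm} states that
\[
\Ent[e^{\la F}] \ \le \ \la^2\sum_z\langle \ (F-F^z)_+^2 \ e^{\la F} \ \rangle, \quad \la\ge0 .
\]
By (\ref{D2}) we have $(F-F^z)_+\le2\ve\sum_{|y-z|\le R}w(y)$. Since $\|w\|_2\le\|w\|_p$ this proves (i).

For (ii) we use Talagrand's convex distance inequality \cite{t}, see also \cite[Chapter 7]{blm}. It states that, outside a set of $\xi$ of probability at most $e^{-t^2/4}/P(\mathcal{A})$, one can find for every $w'\ge0$ a configuration $\xi'$ with environment in $\mathcal{A}$ such that $\sum_{z:\xi(z)\ne\xi'(z)}w'(z)\le t\|w'\|_2$. We take $w'(z)=\sum_{|y-z|\le R}w(y)$ and $t$ a small multiple of $M$.

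In case (II) we argue as in \cite{cf}. Let $f$ be a $C^1$ function of finitely many $\om_y$, and let $\pa_yf$ be its gradient in $\om_y$ along the simplex. The chain rule gives
\[
|\pa f/\pa\xi(z)| \ \le \ C\ve\sum_y|h(y-z)|\,|\pa_yf| .
\]
Since $1/p+1/q\ge3/2$, Young's inequality and (\ref{D1}) imply that
\be \label{G2}
\Ent[f^2] \ \le \ C\ve^2\|h\|_q^2 \ \langle \ \|\pa f\|_p^2 \ \rangle .
\ee
This is proved first for $h$ of finite support, and then in general by bounded convergence. Now (\ref{D2}) gives $\|\pa F\|_p\le C\Gamma$ at interior points where $F$ is differentiable, and so Lebesgue almost everywhere. The random environment stays a positive distance from the boundary of $\Om_\kappa$, and $\Gamma$ is continuous. Hence we obtain (\ref{E2}) by applying (\ref{G2}) to $f=e^{\la F'/2}$, with $F'$ a mollification of $F$, and passing to the limit.

For (ii) let $F(\om)$ be the $\ell^r$ distance from $\om$ to $\mathcal{A}$. Then $\|\pa F\|_p\le C$ almost everywhere, so $\Ent[e^{\la F}]\le C\la^2\langle e^{\la F}\rangle$ for all real $\la$. Herbst's argument \cite{l} gives $P(|F-\langle F\rangle|>t)\le2e^{-ct^2}$. As $F=0$ on $\mathcal{A}$ we have $\langle F\rangle\le C$. Therefore $P(F>M)\le Ce^{-cM^2}$, and (\ref{F2}) follows from H\"older's inequality.
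\end{proof}

Let $Q\subset\Z^d$ be finite, $L\ge2$ and $\theta=1-1/L$. We kill the walk with probability $1-\theta$ at each step, and also when it leaves $Q$. Let $\tau$ be its lifetime and define
\be \label{H2}
G(x,y) \ = \ E_{x,\om}\Big[\sum_{0\le t<\tau}1_{\{X_t=y\}}\Big], \quad x,y\in Q.
\ee
\begin{proposition}
Suppose that $A\ge2$ and $P(\|G(x,\cdot)\|_s\le A)\ge1/2$ for every $x\in Q$. There is $c>0$, depending only on the data, such that
\be \label{I2}
P\Big(\max_{x\in Q}\|G(x,\cdot)\|_s>4e^{2A+2\La}\Big) \ \le \ e^4|Q|\exp\left[-\frac{c\La}{A\ve^2}\right] \quad {\rm for \ all \ } \La\ge0 .
\ee
\end{proposition}
\begin{proof}
For $V:Q\ra[0,\infty)$ put $S_V=\sum_{t<\tau}V(X_t)$ and $u_V(x)=E_{x,\om}[e^{-S_V}]$. Then $u_V=1$ outside $Q$, and
\be \label{J2}
u_V(y)=e^{-V(y)}Z(y), \quad {\rm where \ } Z(y)=1-\theta+\theta \, T_\om u_V(y), \quad y\in Q.
\ee
We fix $x\in Q$ and define for $\om\in\Om_\kappa$
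\be \label{K2}
U(\om) \ = \ U_x(\om) \ = \ \max_{V\ge0}\big\{-\log u_V(x)-A\|V\|_m\big\} .
\ee
Since $u_V(x)\ge e^{-V(x)}/L$ and $A\ge2$, the maximum is attained and $0\le U\le\log L$. Jensen's inequality gives $-\log u_V(x)\le\sum_yG(x,y)V(y)$. The exponents $s,m$ are conjugate, so our assumption implies
\be \label{L2}
P(U=0) \ \ge \ 1/2 .
\ee

We first identify $U$ as a relative entropy. Let $V$ be a maximizer in (\ref{K2}), and write $u=u_V$. Let $\tilde{P}$ be the measure on killed paths with density $e^{-S_V}/u(x)$ with respect to $P_{x,\om}$. Let $g(y)$ be the expected number of visits to $y$ before time $\tau$ under $\tilde{P}$. Then $g(y)$ is the derivative of $-\log u_V(x)$ with respect to $V(y)$. Varying $V$ in a direction $V'\ge0$ gives $\sum gV'\le A\|V'\|_m$, and varying it by a scalar factor gives $\sum gV=A\|V\|_m$. Thus
\be \label{M2}
\|g\|_s\le A, \qquad U \ = \ -\log u(x)-\sum_yg(y)V(y) \ = \ \int\log\frac{d\tilde{P}}{dP_{x,\om}} \ d\tilde{P} .
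\ee
By (\ref{J2}) the measure $\tilde{P}$ is a Doob transform. It is the law of the Markov chain which moves from $y$ to $y+e$ with probability $\theta\om_y(e)u(y+e)/Z(y)$, and is killed with probability $(1-\theta)/Z(y)$. The relative entropy in (\ref{M2}) is therefore $\sum_yg(y)H(y)$, where $H(y)$ is the relative entropy of one step from $y$. By Pinsker's inequality
\[
H(y)\ge\frac12\Delta(y)^2, \qquad \Delta(y)=\theta\sum_e\om_y(e)\left|\frac{u(y+e)}{Z(y)}-1\right| .
\]
We conclude from (\ref{B2}) and (\ref{M2}) that
\be \label{N2}
\|g\Delta\|_p^2 \ \le \ 2AU .
\ee

Next we vary the environment, keeping $V$ fixed. Let $G_V(\cdot,\cdot)$ be the Green's function in $Q$ of the sub-Markov kernel $\theta e^{-V(y)}\om_y(e)$, so that $g(y)=G_V(x,y)u(y)/u(x)$. We claim that a change of $\om$ within $\Om_\kappa$ at a single site $z\in Q$ changes $G_V(x,y)$ by at most a factor $\kappa^{-2}$. To see this let $\psi(x')$ be the probability that the sub-Markov chain started at $x'$ reaches $z$. Let $G^\circ(x',y)$ be its expected number of visits to $y$ strictly before it reaches $z$. Both vanish for $x'\notin Q$, and neither depends on $\om_z$. With $\theta_z=\theta e^{-V(z)}$ we have
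\[
G_V(x,y) \ = \ G^\circ(x,y)+\psi(x) \ \frac{1_{\{y=z\}}+\theta_z\sum_e\om_z(e)G^\circ(z+e,y)}{1-\theta_z+\theta_z\sum_e\om_z(e)[1-\psi(z+e)]} \ .
\]
The numerator and denominator are affine in $\om_z$ with non-negative coefficients, and the claim follows.

Now let $\om'$ be as in (\ref{D2}), and denote the corresponding quantities by primes. Subtracting the equations (\ref{J2}) for $u$ and $u'$ yields
\[
u'(x)-u(x) \ = \ \sum_{y\in Q}G'_V(x,y) \ \theta e^{-V(y)}\sum_e[\om'_y(e)-\om_y(e)] \ [u(y+e)-Z(y)] .
\]
We were able to insert $Z(y)$ since $\om'_y-\om_y$ sums to zero. The claim, applied at most $(2R+1)^d$ times, gives $G'_V\le CG_V$. Using $V$ as a trial function for $U(\om')$ we obtain
\be \label{O2}
U(\om)-U(\om') \ \le \ \log\frac{u'(x)}{u(x)} \ \le \ \frac{u'(x)-u(x)}{u(x)} \ \le \ C\sum_yg(y)\Delta(y)|\om_y-\om'_y| .
\ee

Since $U$ is bounded, (\ref{N2}) and (\ref{O2}) show that it is Lipschitz. They also show that Lemma 2.1(i) applies with $\Gamma^2=CAU$. Thus
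\be \label{P2}
\Ent[e^{\la U}] \ \le \ \sigma\la^2\langle \ Ue^{\la U} \ \rangle \quad {\rm for \ } \la\ge0, \quad {\rm where \ } \sigma=CA\ve^2 .
\ee
We integrate this in the way that is usual for self-bounding functions \cite{ma,blm}. Letting $\la\ra0$ gives ${\rm Var}[U]\le2\sigma\langle U\rangle$, while (\ref{L2}) gives ${\rm Var}[U]\ge\langle U\rangle^2/2$. Hence $\langle U\rangle\le4\sigma$. If $\Psi(\la)=\log\langle e^{\la U}\rangle$ then (\ref{P2}) reads $(\Psi/\la)'\le\sigma\Psi'$, so $\Psi(\la)/\la\le\langle U\rangle+\sigma\Psi(\la)$. Taking $\la=1/2\sigma$ we conclude that
\be \label{Q2}
\langle \ e^{U/2\sigma} \ \rangle \ \le \ e^4 .
\ee

By (\ref{Q2}) it remains to bound $G$ on the event that $U_x\le\La$ for all $x\in Q$. Let $V\ge0$ with $\|V\|_m\le1$, and put $\beta=e^{-A-\La}/2$. From (\ref{K2}) we have $E_{x,\om}[e^{-S_V}]\ge2\beta$, whence $P_{x,\om}(S_V\le\log(1/\beta))\ge\beta$ for every $x\in Q$. We apply the strong Markov property when the partial sums of $S_V$ first exceed $\log(1/\beta)$. Since $V\le1$ this gives
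\[
\max_xE_{x,\om}[S_V] \ \le \ 1+\log(1/\beta)+(1-\beta)\max_xE_{x,\om}[S_V] .
\]
Hence $\sum_yG(x,y)V(y)=E_{x,\om}[S_V]\le\beta^{-2}$, and by duality $\|G(x,\cdot)\|_s\le\beta^{-2}$.
\end{proof}

\section{Proof of Theorem 1.2}
Let $k\ge1$ be as in Theorem 1.3; for Theorem 1.2 one takes $k=1$. We fix
\be \label{A3}
\ga=\frac{\al}{128d}, \quad \eta=\frac{\ga}{8k}, \quad n=\frac{d+1}{\eta}, \quad \zeta=\frac{\eta}{8d}, \quad K=\frac{nd+d+1}{\zeta} \ .
\ee
Constants $C,c$, and the meaning of ``$\ve$ small'' and ``$\ell$ large'', depend only on $k$ and the data.

Let $\bar{T}_\ell(\cdot)=\langle T^\ell(0,\cdot)\rangle$ be the averaged law of the walk, with mean $\mu_\ell$ and covariance matrix $\Sigma_\ell$. For $\ell\ge1$ we define
\begin{align*}
Y_1(\ell,x) \ &= \ \ell^{d/2}\max_yT^\ell(x,y), \\
Y_2(\ell,x) \ &= \ \sup\big\{|T^\ell v(x+e)-T^\ell v(x)| \ : \ e\in\mathcal{E}, \ \ {\rm Lip}(v)\le1 {\rm \ or \ } \|v\|_\infty\le\sqrt{\ell}\big\}, \\
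Y_3(\ell) \ &= \ \ell^{-1/2}\Big[\sum_y\bar{T}_\ell(y)|y-\mu_\ell|^4\Big]^{1/4} .
\end{align*}
Keeping the law of the field $a$ fixed, we put
\[
\Phi_\ell(\ve) \ = \ \langle Y_1(\ell,0)^n\rangle^{1/n}+\langle Y_2(\ell,0)^n\rangle^{1/n}+Y_3(\ell) .
\]
This is continuous in $\ve$, with a modulus of continuity depending only on $\ell,d$. When $\ve=0$ the walk is a sum of i.i.d.\ bounded aperiodic steps, so the classical estimates for such sums give $A_0=1+\sup_\ell\Phi_\ell(0)<\infty$.

\begin{proposition}
If $\ve$ is small then $\Phi_\ell(\ve)\le A_0\ell^\eta$ for all $\ell\ge1$.
\end{proposition}
In Lemmas 3.1--3.4 we assume that $\ve$ is small and that for some integer $N$,
\be \label{B3}
\Phi_\ell(\ve) \ \le \ 2A_0\ell^\eta \quad {\rm for \ } 1\le\ell\le N .
\ee
No constant will depend on $N$. Let $\mathcal{R}_\ell$ be the closed set of environments in $\Om_\kappa$ such that
\be \label{C3}
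Y_2(j,x) \ \le \ C_1\ell^{2\eta} \quad {\rm for \ } 1\le j\le\ell, \ |x|\le3\ell .
\ee
Since $n\eta=d+1$, Chebyshev's inequality and (\ref{B3}) allow us to fix $C_1$ so that $P(\mathcal{R}_\ell)\ge3/4$ for all $\ell\le N$. If $T'$ is the transition operator of a second environment $\om'$, then
\be \label{D3}
T^j-(T')^j \ = \ \sum_{t=0}^{j-1}T^t(T-T')(T')^{j-1-t} \ ,
\ee
and $|(T-T')f(y)|\le C|\om_y-\om'_y|\max_e|f(y+e)-f(y)|$.

\begin{lem}
Let $2\le\ell\le N$, and let $\mathcal{A}\subset\Om_\kappa$ be a closed set depending on finitely many sites with $P(\mathcal{A})\ge1/2$. Outside an event of probability at most $C\ell^{-K}$, there exists for each $|x|\le\ell$ an environment $\om'\in\mathcal{A}\cap\mathcal{R}_\ell$ such that
\be \label{E3}
\sum_y\sum_{t<\ell}[T^t(0,y)+T^t(x,y)] \ |\om_y-\om'_y| \ \le \ C\ell^{1/2-\al+3\eta},
\ee
\be \label{F3}
W\big(T^j(0,\cdot),(T')^j(0,\cdot)\big) \ \le \ C\ell^{1/2-\al/2} \quad {\rm for \ } j\le\ell .
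\ee
\end{lem}
\begin{proof}
Let $G$ be the Green's function (\ref{H2}) with $L=\ell$ and $Q=\{|y|\le3\ell\}$. A sub-probability $f$ on $\Z^d$ satisfies $\|f\|_s\le\|f\|_\infty^{1/m}$. For $t>\ell$ the transition probabilities of the walk killed outside $Q$ are at most $\ell^{-d/2}\max_{z\in Q}Y_1(\ell,z)$, and the mean of this quantity is at most $C\ell^{-d/2+2\eta}$. Hence by (\ref{B3}) and Jensen's inequality, for $x\in Q$,
\[
\langle \ \|G(x,\cdot)\|_s \ \rangle \ \le \ 1+C\sum_{t=1}^\ell t^{(-d/2+\eta)/m}+C\ell^{1+(-d/2+2\eta)/m} \ \le \ C .
\]
Here we used $d/2-m=r\al>2\eta$. Thus Proposition 2.1 applies with a constant $A$. We take $\La=\eta\log\ell$. For small $\ve$ it follows that $\max_x\|G(x,\cdot)\|_s\le C\ell^{2\eta}$ outside an event of probability $C\ell^{-K}$.

Put $w(y)=\sum_{t<\ell}[T^t(0,y)+T^t(x,y)]$. Then $\|w\|_1=2\ell$ and $w\le4G(0,\cdot)+4G(x,\cdot)$, so (\ref{C2}) gives $\|w\|_p\le C\ell^{1/2-\al+2\eta}$. We obtain (\ref{E3}) by applying Lemma 2.1(ii) to $\mathcal{A}\cap\mathcal{R}_\ell$ with $M=\ell^\eta$. If ${\rm Lip}(v)\le1$, then (\ref{C3}), (\ref{D3}), (\ref{E3}) give $|T^jv(0)-(T')^jv(0)|\le C\ell^{1/2-\al+5\eta}$. This implies (\ref{F3}).
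\end{proof}

For the present we set $b=\mu_N/N$ and $\Sigma=\Sigma_N/N$, and define $\mathcal{N}_\ell$ with these parameters.
\begin{lem}
For $1\le\ell\le N$ one has
\be \label{G3}
|\mu_\ell-\ell b|\le C\ell^{1/2-\al/2}, \qquad |\Sigma_\ell-\ell\Sigma|\le C\ell^{1-\al/8},
\ee
\be \label{H3}
\big\langle \ W\big(T^\ell(0,\cdot),\mathcal{N}_\ell\big) \ \big\rangle \ \le \ C\ell^{1/2-2\ga} .
\ee
Furthermore $b,\Sigma$ converge as $\ve\ra0$ to the mean and covariance of $\pi$, uniformly in $N$. In particular $cI_d\le\Sigma\le CI_d$.
\end{lem}
\begin{proof}
Let $j\le\ell\le N$ and ${\rm Lip}(v)\le1$. We apply Lemma 3.1 to the set on which $T^jv(0)$ is at most its median, and to the set on which it is at least its median. By (\ref{F3}), $T^jv(0)$ is within $C\ell^{1/2-\al/2}$ of its median outside an event of probability $C\ell^{-K}$. We always have $|T^jv(0)-v(0)|\le\ell$, and $K\ge d+1$. Translation invariance therefore gives
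\be \label{I3}
\Big\langle \ \max_{|x|\le\ell}\big|T^jv(x)-\langle T^jv(x)\rangle\big| \ \Big\rangle \ \le \ C\ell^{1/2-\al/2} .
\ee
Writing $T^{i+j}v=T^i(T^jv)$ we deduce that
\be \label{J3}
W(\bar{T}_{i+j},\bar{T}_i*\bar{T}_j) \ \le \ C(i+j)^{1/2-\al/2} \quad {\rm for \ } i+j\le N.
\ee

Put $\ell=i+j$. Then (\ref{J3}) gives $|\mu_{\ell}-\mu_i-\mu_j|\le C\ell^{1/2-\al/2}$. By Kantorovich duality the centered versions of the two measures in (\ref{J3}) can be coupled so that the difference has $L^1$ norm at most $C\ell^{1/2-\al/2}$. Both have $L^4$ norm at most $C\ell^{1/2+\eta}$ by (\ref{B3}). Interpolating, the difference has $L^2$ norm at most $C\ell^{1/2-\al/6+\eta}$. Hence $|\Sigma_\ell-\Sigma_i-\Sigma_j|\le C\ell^{1-\al/8}$.

Now let $f_j$ denote either $\mu_j-jb$ or $\Sigma_j-j\Sigma$. Then $f_0=f_N=0$ and $|f_{i+j}-f_i-f_j|\le C_2(i+j)^\sigma$, where $\sigma<1$ is the exponent just found. Let $f^*=\max_j|f_j|$. For $j\le N/2$ we have $2|f_j|\le f^*+C_2N^\sigma$, and for $j>N/2$ we have $|f_j|\le|f_{N-j}|+C_2N^\sigma$. Hence $f^*\le3C_2N^\sigma$. Iterating the inequality $2|f_j|\le|f_{2j}|+C_2(2j)^\sigma$ until the index exceeds $N/2$, we get $|f_j|\le Cj^\sigma$. This is (\ref{G3}).

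For any $\ell_1$, with $j=\min(N,\ell_1)$, it follows that $(b,\Sigma)$ is within $C\ell_1^{-\al/8}$ of $(\mu_j/j,\Sigma_j/j)$. The latter pair converges to the mean and covariance of $\pi$ as $\ve\ra0$. This proves the last assertion of the lemma.

Next we compare $\bar{T}_\ell$ with $\mathcal{N}_\ell$ by Lindeberg's method. Write $\ell$ as a sum of $I=\lceil\ell^{\al/16}\rceil$ positive integers $j_1,\dots,j_I$ which differ by at most $1$. By (\ref{J3}),
\[
W(\bar{T}_\ell,\bar{T}_{j_1}*\cdots*\bar{T}_{j_I}) \ \le \ CI\ell^{1/2-\al/2} .
\]
Let ${\rm Lip}(v)\le1$ and mollify $v$ on the scale $H=\ell^{1/2-\al/128}$. This changes $v$ by at most $CH$, and the derivatives of order $i=1,2,3$ of the result are bounded by $CH^{1-i}$. We replace the factors $\bar{T}_j$ by $\mathcal{N}_j$ one at a time, expanding to third order about $jb$. By (\ref{B3}) and (\ref{G3}) each replacement costs at most
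\[
C\big[\ell^{1/2-\al/2}+H^{-1}\ell^{1-\al/8}+H^{-2}(\ell/I)^{3/2}\ell^{3\eta}\big] .
\]
Since $3\eta\le\al/128$, summing the errors gives
\be \label{K3}
W(\bar{T}_\ell,\mathcal{N}_\ell) \ \le \ C\ell^{1/2-\al/128} .
\ee

Finally we compare $T^\ell(0,\cdot)$ with $\bar{T}_\ell$. Put $\beta=\al/(8d+8)$, and now let $H=\ell^{1/2-\beta}$. Let $\chi_z, \ z\in H\Z^d,$ be the piecewise multilinear partition of unity, so ${\rm Lip}(\chi_z)\le C/H$. If ${\rm Lip}(v)\le1$ and $v(\mu_\ell)=0$ then
\[
\Big|v(y)-\sum_{|z-\mu_\ell|\le\ell^{1/2+\beta}}v(z)\chi_z(y)\Big| \ \le \ CH+C\ell^{-1/2-\beta}|y-\mu_\ell|^2 .
\]
The sum has at most $C\ell^{2d\beta}$ terms, with coefficients bounded by $\ell^{1/2+\beta}$. We apply (\ref{I3}) to each $\chi_z$, and (\ref{B3}) to the right hand side. This yields
\[
\big\langle W(T^\ell(0,\cdot),\bar{T}_\ell)\big\rangle \ \le \ C\ell^{1/2-\beta+2\eta}+C\ell^{(2d+2)\beta+1/2-\al/2} \ \le \ C\ell^{1/2-2\ga} .
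\]
Together with (\ref{K3}) this proves (\ref{H3}).
\end{proof}

\begin{lem}
Let $1\le\ell\le N$. Outside an event of probability at most $C\ell^{-K}$,
\be \label{L3}
W\big(T^\ell(0,\cdot),\mathcal{N}_\ell\big) \ \le \ C\ell^{1/2-2\ga},
\ee
\be \label{M3}
\|T^\ell(x,\cdot)-T^\ell(0,\cdot)\|_1 \ \le \ C\big[|x|\ell^{-1/2}+\ell^{-\ga}\big] \quad {\rm for \ all \ } x\in\Z^d .
\ee
\end{lem}
\begin{proof}
We may assume that $\ell$ is large. By (\ref{H3}) the inequality (\ref{L3}) holds on a closed set of probability at least $1/2$. Applying (\ref{F3}) to this set proves (\ref{L3}) with a larger constant and the stated probability.

In (\ref{M3}) we may assume $|x|\le\sqrt{\ell}$. Let $j=[\ell/2]$, and let $\mathcal{A}$ be the set of environments in which the translate of (\ref{L3}) at time $j$ holds for every starting point $|z|\le\sqrt{\ell}$. Then $P(\mathcal{A})\ge1/2$. Let $\om'\in\mathcal{A}\cap\mathcal{R}_\ell$ be given by Lemma 3.1. For $\|v\|_\infty\le1$ and $0\le i\le\ell/4$ we put $v_i=T^iv$, so that $T^\ell v=T^{\ell-i}v_i$. By (\ref{C3}) and (\ref{D3}), for $z=0$ or $z=x$,
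\[
|T^\ell v(z)-(T')^{\ell-i}v_i(z)| \ \le \ C\ell^{2\eta}\sum_{t<\ell-i}(\ell-i-t)^{-1/2}\sum_yT^t(z,y)|\om_y-\om'_y| .
\]
For each $t$ the average over $i$ of $(\ell-i-t)^{-1/2}1_{\{t<\ell-i\}}$ is at most $C\ell^{-1/2}$. Hence by (\ref{E3}) there is an $i$ such that the right hand side is at most $C\ell^{-\al+5\eta}$ for both values of $z$.

For this $i$ write $(T')^{\ell-i}v_i=(T')^jf$ with $f=(T')^{\ell-i-j}v_i$. Since $\ell-i-j\ge\ell/4$, (\ref{C3}) shows that $f$ has Lipschitz constant at most $C\ell^{2\eta-1/2}$ on the cube $\{|y|\le3\ell\}$. We extend $f$ from this cube to $\R^d$, preserving the Lipschitz constant and the bound $|f|\le1$. Since $\om'\in\mathcal{A}$,
\[
\Big|(T')^jf(z)-\int f(z+y) \ d\mathcal{N}_j(y)\Big| \ \le \ C\ell^{2\eta-2\ga}, \quad z=0,x .
\]
The two Gaussian integrals differ by at most $C|x|\ell^{-1/2}$, because $|f|\le1$ and $\Sigma\ge cI_d$. This proves (\ref{M3}).
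\end{proof}

The estimates of Lemma 3.3 can be iterated down to a very small power of $\ell$. This is the scheme of large scale regularity theory \cite{al,as}. An induction which carries a regularity estimate together with the central limit theorem is also the basis of \cite{sz}.
\begin{lem}
For $1\le\ell\le N$ one has $\Phi_\ell(\ve)\le C\ell^{\eta/2}$, and
\be \label{N3}
\sum_y\langle \ T^\ell(0,y)^n \ \rangle^{1/n} \ \le \ C\ell^{\eta} .
\ee
\end{lem}
\begin{proof}
We may assume that $\ell$ is large. Let $J=\lceil\ell^\zeta\rceil$. Let $\mathcal{G}$ be the event that the translates of (\ref{L3}), (\ref{M3}) hold at all times $j$ with $J\le j\le\ell$ and all base points $|x|\le5\ell$. By (\ref{A3}),
\be \label{O3}
P(\mathcal{G}^c) \ \le \ C\ell^{d+1-\zeta K} \ = \ C\ell^{-nd} .
\ee
We fix $\om\in\mathcal{G}$, and estimate in turn the displacement, the density and the gradient.

Put $Z_i=X_i-X_0-ib$ and let $J^2\le j\le\ell$. For $i\le j$ and $|x|\le5\ell$ we have $E_{x,\om}|Z_i|\le C\sqrt{j}$. This follows from (\ref{L3}) if $i\ge J$, and from $|Z_i|\le2i$ otherwise. Hence $P_{x,\om}(|Z_i|>C_3\sqrt{j})\le1/4$ for a constant $C_3$. The strong Markov property, applied when $|Z_i|$ first exceeds $2C_3\sqrt{j}$, gives
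\[
\frac34 \ P_{x,\om}\Big(\max_{i\le j}|Z_i|>2C_3\sqrt{j}\Big) \ \le \ P_{x,\om}\big(|Z_j|>C_3\sqrt{j}\big) \ \le \ \frac14, \quad |x|\le4\ell .
\]
Applying this at the successive times at which $Z$ has moved a further distance $2C_3\sqrt{j}$, we obtain
\be \label{P3}
P_{x,\om}\big(|Z_j|>\la\sqrt{j}\big) \ \le \ Ce^{-c\la} \quad {\rm for \ } \la\ge0, \ |x|\le3\ell, \ J^2\le j\le\ell .
\ee
We now take $\la=(\log\ell)^2$, so the right hand side of (\ref{P3}) is at most $\ell^{-d-2}$.

Fix an integer $M$ with $(d+1)/2M\le\zeta\ga$, and an integer $i_0$ with $3\zeta\le i_0/M\le4\zeta$. Put $j_i=\lceil\ell^{i/M}\rceil$ for $i_0\le i\le M$. Then $j_M=\ell$, and $j_{i+1}-j_i\ge j_{i+1}/2\ge j_i\ge J^2$ for large $\ell$.

For the density we fix $|y|\le\ell$ and put $\Theta_i=\max_xT^{j_i}(x,y)$. Only points $|x|\le2\ell$ are involved. By (\ref{P3}) we have $T^{j_i}(z,y)\le\ell^{-d-2}$ unless $z$ lies in the cube $B$ with center $y-j_ib$ and radius $\la\sqrt{j_i}$. We test (\ref{L3}) against a function with values in $[0,1]$ which equals $1$ on $B$, vanishes outside the doubled cube, and has Lipschitz constant at most $j_i^{-1/2}$. This gives
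\[
\sum_{z\in B}T^{j_{i+1}-j_i}(x,z) \ \le \ C\la^d\ell^{-d/2M}+C\ell^{1/2M-\zeta\ga} \ \le \ C\la^d\ell^{-d/2M} .
\]
Thus $\Theta_{i+1}\le C\la^d\ell^{-d/2M}\Theta_i+\ell^{-d-2}$. Since $\Theta_{i_0}\le1$ we conclude that
\be \label{Q3}
Y_1(\ell,0) \ \le \ C\la^{dM}\ell^{2d\zeta} .
\ee

For the gradient let $\|v\|_\infty\le1$, and let $O_i$ be the oscillation of $T^{\ell-j_i}v$ on the cube $D_i=\{|x-j_ib|\le2\la\sqrt{j_i}\}$. By (\ref{P3}), a walk started in $D_i$ is in $D_{i+1}$ after $j_{i+1}-j_i$ steps, except with probability $\ell^{-d-2}$. By (\ref{M3}), the laws of two such walks at this time differ in $\ell^1$ by at most $C\la\ell^{-1/2M}$. Therefore
\[
O_i \ \le \ C\la\ell^{-1/2M}O_{i+1}+C\ell^{-d-2}, \qquad O_M\le2 .
\]
A walk started at $e\in\mathcal{E}$ is in $D_{i_0}$ at time $j_{i_0}$, except with probability $\ell^{-d-2}$. It follows that $|T^\ell v(e)-T^\ell v(0)|\le C\la^M\ell^{2\zeta-1/2}$. If instead ${\rm Lip}(v)\le1$, we subtract $v(\ell b)$ and truncate at height $2\la\sqrt{\ell}$. By (\ref{P3}) the truncation changes $T^\ell v(e)$ by at most $C\ell^{-d-1}$. Hence
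\be \label{R3}
Y_2(\ell,0) \ \le \ C\la^{M+1}\ell^{2\zeta} .
\ee

On $\mathcal{G}^c$ we use (\ref{O3}) and the bounds $Y_1\le\ell^{d/2}$, $Y_2\le2\ell+1$, $|Z_\ell|\le2\ell$. From (\ref{P3}) we then get $\langle E_{0,\om}|Z_\ell|^4\rangle\le C\ell^2$, and so $Y_3(\ell)\le C$. Since $2d\zeta=\eta/4$, (\ref{Q3}) and (\ref{R3}) give $\Phi_\ell(\ve)\le C\ell^{\eta/2}$.

In (\ref{N3}) there are at most $C\la^d\ell^{d/2}$ terms with $|y-\ell b|\le\la\sqrt{\ell}$, each bounded by $C\ell^{-d/2+\eta/2}$. There are at most $(2\ell+1)^d$ other non-zero terms, each bounded by $C\ell^{-d}$ by (\ref{O3}), (\ref{P3}).
\end{proof}

\begin{proof}[Proof of Proposition 3.1]
By Lemma 3.4 there is an $\ell_0$, independent of $N$ and of small $\ve$, such that (\ref{B3}) implies $\Phi_\ell(\ve)\le A_0\ell^\eta$ for $\ell_0\le\ell\le N$. We choose $\ve_0$ small enough that also $\Phi_\ell(\ve)\le A_0$ for $\ell<\ell_0$ and $\ve\le\ve_0$. Then for each $N$ the continuous function $\max_{\ell\le N}\ell^{-\eta}\Phi_\ell(\ve)$ of $\ve\in[0,\ve_0]$ takes no value in $(A_0,2A_0]$. It is less than $A_0$ at $\ve=0$, so it never exceeds $A_0$.
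\end{proof}

\begin{proof}[Proof of Theorem 1.2]
By Proposition 3.1 the assumption (\ref{B3}) holds for every $N$. The inequalities (\ref{G3}) show that $\mu_N/N$ and $\Sigma_N/N$ converge as $N\ra\infty$. From now on $b,\Sigma$ denote the limits. They satisfy (\ref{G3}) for all $\ell$, and so Lemmas 3.2--3.4 hold for all $\ell$ with these parameters.

We have $\sum_\ell\langle T^\ell(0,0)\rangle<\infty$, so the walk is transient. The law of large numbers follows from $\langle E_{0,\om}|X_\ell-\ell b|^4\rangle\le C\ell^2$ and the Borel--Cantelli lemma. Since $K>4d+12$, (\ref{L3}) and the Borel--Cantelli lemma show that for almost every $\om$ and all large $\ell$,
\be \label{S3}
W\big(T^j(x,x+\cdot),\mathcal{N}_j\big) \ \le \ C\ell^{1/2-2\ga} \quad {\rm for \ all \ } j\le\ell, \ |x|\le\ell .
\ee
Note that (\ref{S3}) is trivial for $j\le\ell^{1/4}$. By the Markov property, (\ref{S3}) implies convergence of the finite dimensional distributions of (\ref{E1}). It also gives $E_{x,\om}|X_j-x-jb|\le C\sqrt{j}+C\ell^{1/2-2\ga}$, uniformly over the points $x$ which can be reached by time $\ell$. Tightness now follows from the strong Markov property and Aldous' criterion \cite{ald}.

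Suppose next that $\pi(0)=0$. Let $B_t$ be a sum of $t$ independent fair Bernoulli variables, independent of the walk. Then $X'_t=X_{B_t}$ has transition operator $(I+T)/2$, so the case already proved applies to it. Let $b',\Sigma'$ be its parameters. Transience and the law of large numbers for $X$ follow, with $b=2b'$. For $Z_t=X_t-tb$ we have
\[
Z_{B_t}+(B_t-t/2)b \ = \ X'_t-tb' .
\]
After diffusive rescaling, the second term on the left and the right hand side are tight with continuous limits. The process $B_t$ takes every non-negative integer value and $B_t/t\ra1/2$, so the same is true of $Z$. The processes $Z$ and $B$ are independent. Dividing characteristic functions, we see that every limit point of (\ref{E1}) is a Brownian motion with covariance $\Sigma=2\Sigma'-\frac12b\otimes b$. By Lemma 3.2 this matrix tends to the covariance of $\pi$ as $\ve\ra0$, so it is positive definite for small $\ve$.

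The last statement of the theorem follows from the law of large numbers if $b\cdot u\ne0$. If $b\cdot u=0$, the invariance principle and $u\cdot\Sigma u>0$ give $P_{0,\om}(\inf_tX_t\cdot u\ge-M)=0$ for every $M$. Hence $P_{0,\om}(X_t\cdot u\ra+\infty)=0$.
\end{proof}

\section{Proof of Theorem 1.3}
We take $\del=\ga/4$. Then (\ref{F1}) follows from (\ref{L3}), since $K\ge k$.

Let $\hat{g}_i(x)=\mathcal{N}_i(x+[0,1)^d)$ for $x\in\Z^d$. Let $1\le j<\ell$ and $i=\ell-j$. By (\ref{L3}) the distance $W(T^i(0,\cdot),\hat{g}_i)$ has $L^2(P)$ norm at most $C\ell^{1/2-2\ga}$. If $\|v\|_\infty\le1$, then on the cube $\{|x|\le3\ell\}$ the function $T^jv$ has Lipschitz constant at most $Cj^{-1/2}\max_{|x|\le3\ell}Y_2(j,x)$. By Proposition 3.1 this has $L^2(P)$ norm at most $Cj^{-1/2}\ell^{2\eta}$. The mass of $\hat{g}_i$ outside the cube is at most $Ce^{-c\ell}$. Writing $T^\ell v=T^i(T^jv)$ and using the Schwarz inequality, we obtain
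\be \label{A4}
\sum_y\Big\langle \ \Big|T^\ell(0,y)-\sum_x\hat{g}_{\ell-j}(x)T^j(x,y)\Big| \ \Big\rangle \ \le \ C\ell^{1/2-\ga}j^{-1/2} .
\ee

Define $\rho_\ell(y)=\sum_xT^\ell(x,y)$, which has mean $1$. We have
\[
\rho_\ell(0)-\rho_j(0) \ = \ \sum_z\Big[T^\ell(z,0)-\sum_x\hat{g}_{\ell-j}(x-z)T^j(x,0)\Big] .
\]
By translation invariance and (\ref{A4}), $\langle|\rho_\ell(0)-\rho_j(0)|\rangle\le C\ell^{-\ga}$ for $\ell/2\le j\le\ell$. Hence $\rho_j(y)$ converges in $L^1(P)$ to a translation invariant field $\rho(y)$ with mean $1$, and
\be \label{B4}
\langle \ |\rho(y)-\rho_j(y)| \ \rangle \ \le \ Cj^{-\ga} .
\ee
By (\ref{N3}) we have $\langle\rho_\ell(0)^n\rangle^{1/n}\le C\ell^\eta$. Since $n\ge2k$, interpolation gives
\[
\langle|\rho_{2j}(0)-\rho_j(0)|^k\rangle^{1/k} \ \le \ Cj^{\eta-\ga/2k} .
\]
This is summable over dyadic $j$, so $\langle\rho(0)^k\rangle\le C$.

The identity $\rho_{\ell+1}(y)=\sum_x\rho_\ell(x)T(x,y)$ passes to the limit. In particular $\rho(y+e)\ge\kappa\rho(y)$ for $e\in\mathcal{E}$, so the event $\{\rho(0)=0\}$ is translation invariant. The field $\xi$ is ergodic. This is clear in case (I). In case (II) the Poincar\'{e} inequality shows that spatial averages of smooth local functions of $\xi$ have vanishing variance. Hence $\rho>0$ almost surely.

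To prove (\ref{G1}) we may assume that $\ell$ is large, and we take $j=[\ell^{1-\ga}]$. The right hand side of (\ref{A4}) is then at most $C\ell^{-\ga/2}$. The Gaussian densities satisfy
\[
\sum_y|\hat{g}_{\ell-j}(y-z)-g_\ell(y)| \ \le \ C\big[(1+|z-jb|)\ell^{-1/2}+j/\ell\big] .
\]
Since $\langle T^j(x,y)\rangle=\bar{T}_j(y-x)$ and $\sum_z\bar{T}_j(z)|z-jb|\le C\sqrt{j}$, it follows that
\be \label{C4}
\sum_y\Big\langle \ \Big|\sum_x\hat{g}_{\ell-j}(x)T^j(x,y)-g_\ell(y)\rho_j(y)\Big| \ \Big\rangle \ \le \ C\ell^{-\ga/2} .
\ee
The inequality (\ref{G1}) follows from (\ref{A4}), (\ref{B4}) and (\ref{C4}). \qed

\end{document}
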